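\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\As}{As}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
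\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\p}{\mathfrak p}
\newcommand{\Nm}{\mathrm N}
\newcommand{\wl}{\mathbf w}

\title{Nonvanishing of anticyclotomic twists for $\GL_2$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of Mazur's nonvanishing conjecture for all
modular elliptic curves over imaginary quadratic fields. In
particular, if such a curve $E$ is not isogenous to its conjugate, then
$L(E,\chi,1)\neq0$ for all but finitely many ring class characters
$\chi$ of $p$-power conductor. The prime $p$ and the conductor of $E$
are arbitrary.

More generally, we find twists with the least possible order of
vanishing for cuspidal representations of $\GL_2$ of weight two over
any CM field, without a self-duality hypothesis. It follows that no
branch of their $p$-adic $L$-functions is identically zero. The proof
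evaluates a first moment whose main terms are values of Asai
$L$-functions. The remaining terms are controlled by a logarithmic
saving in the mean of the Hecke eigenvalues over a sparse lattice.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be an imaginary quadratic field and let $E$ be an elliptic
curve over $K$. We call $E$ modular if $L(E,s)=L(s-\frac12,\pi)$ for a
cuspidal automorphic representation $\pi$ of $\GL_2(\A_K)$ of weight
two. For curves defined over $\Q$, Mazur \cite{Mazur} predicted that in
an anticyclotomic tower the twisted $L$-functions almost always vanish
at the centre only to the order forced by their functional equations.
Greenberg \cite{Greenberg} proposed the same principle for other
$p$-adic families. For a curve defined over $K$, it reads as follows.

\begin{conjecture}\label{conj:mazur}
Let $E/K$ be modular and let $p$ be a prime. For all but finitely many
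ring class characters $\chi$ of $K$ of $p$-power conductor,
\[
 \ord_{s=1}L(E,\chi,s)=e(E,\chi).
\]
Here $e(E,\chi)=1$ if $E$ is $K$-isogenous to its conjugate $E^c$ and
the root number of $L(E,\chi,s)$ is $-1$, and $e(E,\chi)=0$ otherwise.
\end{conjecture}

A general curve over $K$ is not isogenous to its conjugate. The
functional equation then relates two different $L$-functions, and the
prediction is simply that $L(E,\chi,1)\neq0$ for almost all $\chi$.

\subsection{Summary of known results}

Earlier work either concerns curves that descend to $\Q$ or allows the
twists to ramify at varying primes.

\begin{theorem}\label{thm:previous}
Let $E/K$ be modular. In \textup{(1)} and \textup{(2)}, assume that $E$
is defined over $\Q$ and that the prime-to-$p$ part of its conductor is
prime to the discriminant of $K$.
\begin{enumerate}[leftmargin=*]
\item If the generic root number is $+1$, then for every large $n$
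there is a ring class character $\chi$ of conductor $p^n$ with
$L(E,\chi,1)\neq0$ \cite{Vatsal02,CV}.
\item If the generic root number is $-1$, the same holds for
$L'(E,\chi,1)$ \cite{Cornut,Vatsal03,CV}.
\item There are infinitely many Hecke characters $\chi$ of $K$ of
finite order with $L(E,\chi,1)\neq0$ \cite{Rohrlich89}.
\end{enumerate}
\end{theorem}

Three methods are relevant here.

\subsubsection*{1}
Vatsal and Cornut use the formulas of Waldspurger, Gross and
Gross--Zagier to pass to CM points, and study those points with
Ratner's theorem. Cornut--Vatsal \cite{CV} and Aflalo--Nekov\'a\v r
\cite{AN} extend this to Hilbert modular forms. The special value
formulas require a conjugate self-dual representation.

\subsubsection*{2}
Rohrlich \cite{Rohrlich89} averages over ray class characters, and his
theorem holds over every number field. To make the ray class groups
large in spite of the units, he uses conductors with many prime
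factors. The argument gives no information in a fixed $p$-adic tower.

\subsubsection*{3}
For curves over $\Q$ with complex multiplication by $K$, Rohrlich
\cite{Rohrlich84} proves Mazur's prediction by averaging over Galois
orbits and applying $p$-adic Diophantine approximation. Templier
\cite{Templier} evaluates a first moment over class group characters
for the base change of a classical cusp form, and Van Order
\cite{VanOrder} studies such moments over ring class characters.

\subsection{Main results}

From now on $K$ is a CM field, $F$ is its maximal totally real
subfield, $d=[F:\Q]$, and $c$ is complex conjugation. Fix a prime $\p$
of $F$ above $p$. Let $\G$ be the Galois group over $K$ of the union of
the ring class fields of $\p$-power conductor, and let $\Delta$ be its
torsion subgroup. Then $\Delta$ is finite and
$\G/\Delta\simeq\Z_p^{[F_\p:\Q_p]}$. We write $\p^{n(\chi)}$ for the
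conductor of a character $\chi$ of $\G$.

We call a unitary cuspidal representation $\pi$ of $\GL_2(\A_K)$
\emph{regular tempered} if its finite components are tempered and each
archimedean component is induced from $(z/|z|)^{k_1}$ and
$(z/|z|)^{k_2}$ for integers $k_1\neq k_2$. Weight two means that
$\{k_1,k_2\}=\{1,-1\}$ at every archimedean place. Every cuspidal
representation of weight two is regular tempered, by the Ramanujan
theorem of \cite[Theorem~1.0.2]{ACC}. The same holds in every parallel
weight \cite{BCGNT}.

We say that $\pi$ is conjugate self-dual if $\pi^c\simeq\pi^\vee$. Put
$e(\pi,\chi)=1$ if $\pi$ is conjugate self-dual and
$\epsilon(\frac12,\pi\otimes\chi)=-1$, and $e(\pi,\chi)=0$ otherwise.
Our main theorem finds a twist of minimal order close to any
sufficiently ramified character.

\begin{theorem}\label{thm:main}
Let $\pi$ be regular tempered and let $m\geq1$. For all but finitely
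many characters $\chi$ of $\G$, there is a character $\xi$ of
$\G/\Delta$ with $n(\xi)\leq n(\chi)-m$ such that
\[
 \ord_{s=1/2}L(s,\pi\otimes\chi\xi)=e(\pi,\chi\xi).
\]
\end{theorem}

If $F_\p=\Q_p$ and $m$ is large, then $\chi\xi$ is a Galois conjugate
of $\chi$. This yields the conjecture.

\begin{theorem}\label{thm:almost-all}
Let $\pi$ have weight two and trivial central character, and assume
that $F_\p=\Q_p$. Then
\[
 \ord_{s=1/2}L(s,\pi\otimes\chi)=e(\pi,\chi)
\]
for all but finitely many characters $\chi$ of $\G$. In particular,
Conjecture~\ref{conj:mazur} holds for every imaginary quadratic field,
every modular elliptic curve over it, and every prime $p$.
\end{theorem}

By Caraiani--Newton \cite{CN}, this applies for example to every
elliptic curve without complex multiplication over $\Q(\sqrt{-1})$,
$\Q(\sqrt{-2})$, $\Q(\sqrt{-3})$ or $\Q(\sqrt{-5})$.

Over a CM field, we can also confine the ramification in Rohrlich's
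theorem to the primes above $p$. Let $\widetilde K$ be the compositum
of all $\Z_p$-extensions of $K$.

\begin{corollary}\label{cor:padic}
Let $K$ be any CM field, $p$ any prime, $\pi$ a regular tempered
representation, and $\mu$ a Hecke character of finite order. There are
infinitely many characters $\chi$ of $\Gal(\widetilde K/K)$ of finite
order such that $\mu\chi$ is ramified at every prime above $p$ and
$L(\frac12,\pi\otimes\mu\chi)\neq0$.
\end{corollary}

Thus no branch of a $p$-adic $L$-function interpolating these values is
identically zero. This covers the $p$-adic $L$-functions of weight two
forms over CM fields constructed in \cite{BW}. In weight two the centre
is the only critical point, so their nonvanishing cannot be read off
from an Euler product.

\begin{remark}
For conjugate self-dual $\pi$ of weight two, our results overlap with
\cite{CV,AN}. The new case is $\pi^c\not\simeq\pi^\vee$. There our
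results are analytic: their consequences for Mordell--Weil ranks depend
on the Birch--Swinnerton-Dyer conjecture. We prove nothing about the
cyclotomic tower alone. When $F_\p\neq\Q_p$, Theorem~\ref{thm:main}
gives one twist in each set $\{\chi\xi\}$, rather than almost all
twists.
\end{remark}

\subsection{A mean value problem}

The twists of conductor $\p^n$ form a family of size about $\Nm\p^n$,
and their $L$-functions have conductor about $\Nm\p^{4n}$. At this
ratio, the trivial bound for the error in the first moment is no
smaller than the main term.

The main term comes from the Fourier coefficients of $\pi$ indexed by
$F\subset K$. It involves $L(1,\As\pi)$ and $L(1,\As\pi^\vee)$. If
$\pi^c\not\simeq\pi^\vee$, a test vector at one split prime removes the
second contribution and keeps the first.

The error comes from the coefficients indexed by elements of $K$ that
lie $\p$-adically close to one of finitely many lines. To state the
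required estimate, fix $0\neq\delta\in\OO_K$ with $\bar\delta=-\delta$,
and put $\Im z=\delta(z-\bar z)$. Write $K_\p=K\otimes_FF_\p$, and call
$t\in K_\p^\times$ \emph{irrational torsion} if its class in
$K_\p^\times/K^\times F_\p^\times$ has finite order greater than one.
Let $\|\alpha\|$ be the largest modulus of a conjugate of
$\alpha\in K$. Finally, let $\lambda^*$ be the majorant of the Hecke
eigenvalues defined in \eqref{eq:majorant}.

\begin{theorem}\label{thm:lattice}
Let $t\in K_\p^\times$ be either $1$ or irrational torsion. For
$n\geq1$, put $X=\Nm\p^{n/d}$ and
\[
 \Lambda_n=\{\alpha\in\OO_K:\Im(t\alpha)\in\p^n\OO_{F,\p}\},
 \qquad
 V(u)=\frac{1+|\log u|}{(1+u)^{3d}}.
\]
Then
\[
 \sum_{\substack{\alpha\in\Lambda_n\\ \Im(t\alpha)\neq0}}
 \frac{\lambda^*(\alpha)}{\|\alpha\|^d}\,
 V\!\left(\frac{\|\alpha\|}{X}\right)\ll(\log X)^{-1/100}.
\]
\end{theorem}

The saving comes from the observation of Elliott--Moreno--Shahidi
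\cite{EMS} that Hecke eigenvalues are small on average in absolute
value. Holowinsky \cite{Holowinsky} uses it in a similar way for
shifted convolution sums.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} describes the torsion classes in $\G$, the
Asai integral and the test vector.

Section~\ref{sec:lattices} estimates Hecke eigenvalues over boxes and
proves Theorem~\ref{thm:lattice}.

Section~\ref{sec:moment} evaluates the first moment and deduces
Theorems~\ref{thm:main} and~\ref{thm:almost-all} and
Corollary~\ref{cor:padic}.

\section{Ring class characters and Whittaker functions}\label{sec:prelim}

Throughout, $\pi$ is regular tempered with central character $\omega$.
The letter $v$ denotes a place of $F$, the letter $w$ a place of $K$,
and $K_v=K\otimes_FF_v$. We write $|\cdot|$ and $|\cdot|_K$ for the
normalized absolute values over $F$ and $K$, so that $|y|_K=|y|^2$ for
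$y\in\A_F^\times$. Let $\psi_F$ be a nontrivial character of $\A_F/F$
and put $\psi=\psi_F\circ\Im$. This is a nontrivial character of
$\A_K/K$, and it is trivial on $\A_F$. Set
\[
 a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad
 u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
 \wl=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]

\subsection{Torsion classes}

Let $U^\p$ be the compact group of ideles of $K$ that have absolute
value one at every place and component $1$ at $\p$. By class field
theory,
\[
 \G=\A_K^\times/K^\times\A_F^\times U^\p.
\]
The denominator is closed, because $K^\times\A_F^\times$ is closed and
$U^\p$ is compact. For $n\geq1$, let $\G_n$ be the image of
$1+\p^n\OO_{K,\p}$. These groups form a basis of open neighbourhoods of
$1$, and $n(\chi)\leq n$ if and only if $\chi$ is trivial on $\G_n$.
See \cite[Section~2]{CV} for the structure of $\G$.

The following dichotomy also underlies \cite{Vatsal03,CV}.

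\begin{lemma}\label{lem:torsion}
Every $\sigma\in\Delta$ is represented by a finite idele $t$ of one of
two kinds:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $t$ is a product, possibly empty, of uniformizers at distinct
primes of $K$ that are ramified over $F$ and do not divide $\p$;
\item $t_\p$ is irrational torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a finite idele $t$ representing $\sigma$, and let $\ell$ be the
order of $\sigma$. Then $t^\ell\in K^\times\A_F^\times U^\p$, so
$t_\p^\ell\in K^\times F_\p^\times$. If
$t_\p\notin K^\times F_\p^\times$, we are in case (ii).

Otherwise we may change the representative so that $t_\p=1$. Write
$t^\ell=\kappa fu$ with $\kappa\in K^\times$, $f\in\A_F^\times$ and
$u\in U^\p$. At $\p$ this gives
$\kappa\in K^\times\cap F_\p^\times=F^\times$. Hence $t_v$ is torsion
in $K_v^\times/F_v^\times\OO_{K,v}^\times$ for every finite $v\neq\p$.
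This group is $\Z$, $0$ or $\Z/2\Z$ according as $v$ is split, inert or
ramified. We are therefore in case (i), after multiplying $t$ by an
element of $\A_F^\times U^\p$.
\end{proof}

We fix such representatives, and take $t=1$ for $\sigma=1$.

\subsection{Test vectors}

For $\varphi\in\pi$, let $W$ be its $\psi$-Whittaker function. Then
\begin{equation}\label{eq:fourier}
 \varphi(a(y)u(x))=\sum_{\alpha\in K^\times}W(a(\alpha y))\,\psi(\alpha yx).
\end{equation}

\begin{definition}
A \emph{test vector} is a vector $\varphi\in\pi$ with $W=\prod_vW_v$
such that
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\varphi$ is finite under the standard maximal compact subgroup
and fixed by $a(U^\p)$;
\item $y\mapsto W_\p(a(y))$ has compact support in $K_\p^\times$.
\end{enumerate}
\end{definition}

For a finite idele $t$, the translate $\varphi_t(g)=\varphi(ga(t))$ is
again a test vector. Let $\wl^\p$ be the adelic matrix equal to $1$ at
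$\p$ and to $\wl$ elsewhere, and put
\[
 \widetilde\varphi(g)=\omega(\det g)^{-1}\varphi(g\wl^\p)
 \ \in\ \pi\otimes\omega^{-1}\simeq\pi^\vee.
\]
From $\wl a(t)=t\,a(t^{-1})\wl$ we get
\begin{equation}\label{eq:tilde}
 \widetilde{\varphi_t}=(\widetilde\varphi)_{t^{-1}}
 \qquad\text{for every idele $t$ with $t_\p=1$}.
\end{equation}
In particular, $\widetilde\varphi$ is a test vector for the regular
tempered representation $\pi^\vee$.

Let $S$ be a finite set of places of $F$ containing $\p$ and the
archimedean places. We assume that outside $S$ the extension $K/F$, the
character $\psi$ and the representation $\pi$ are unramified, and that
$W_v$ is the normalized spherical function. For $w$ not above $S$,
\[
 W_w(a(\varpi_w^k))=\lambda(w^k)\,\Nm w^{-k/2},
 \qquad |\lambda(w^k)|\leq k+1\qquad(k\geq0),
\]
and the function vanishes for $k<0$.

At any finite $w$, temperedness gives
$W_w(a(y))\ll|y|_w^{1/2}(1+|\ord_wy|)$, and the function vanishes for
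large $|y|_w$. At an archimedean $w$, for every $C>0$,
\begin{equation}\label{eq:arch}
 W_w(a(y))\ll_C|y|_w^{1/2}(1+|y|_w)^{-C}.
\end{equation}
Indeed, the local zeta integral has at most the poles of
$\Gamma(s+\frac{|k_1|}2)\Gamma(s+\frac{|k_2|}2)$
\cite[Theorem~6.4]{JL}. Since $k_1\neq k_2$, the pole at $s=0$ is at
most simple, and \eqref{eq:arch} follows by Mellin inversion.

Put $\lambda^*_w=|\lambda(w)|$ for $w$ not above $S$, and
$\lambda_w^*=2$ for the other finite $w$. Set $\lambda^*(0)=0$, and for
$0\neq\alpha\in\OO_K$ define
\begin{equation}\label{eq:majorant}
 \lambda^*(\alpha)=
 \prod_{\substack{w\nmid\p\\ \ord_w\alpha=1}}\lambda^*_w
 \prod_{\substack{w\nmid\p\\ \ord_w\alpha\geq2}}(1+\ord_w\alpha).
\end{equation}

\subsection{The Asai integral}

For a test vector $\varphi$ and $\Re s>0$, put
\[
 A(s,\varphi)=\int_{\A_F^\times}W(a(y))\,|y|^s\,d^\times y
 =\prod_vA_v(s,W_v).
\]
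By the bounds above, this integral converges absolutely, and each local
integral converges for $\Re s>-1$. The unramified calculation
(cf.\ \cite{Flicker}) gives
\begin{equation}\label{eq:asai}
 A(s,\varphi)=
 \frac{L^S(1+s,\As\pi)}{L^S(2+2s,\omega|_{\A_F^\times})}
 \prod_{v\in S}A_v(s,W_v).
\end{equation}

\begin{lemma}\label{lem:asai}
The function $L^S(s,\As\pi)$ is holomorphic away from $s=1$ and has
polynomial growth in vertical strips. Its order at $s=1$ is $-b$ with
$b\in\{0,1\}$. The integer $b$ is the same for $\pi$ and $\pi^\vee$,
and $b=0$ unless $\pi$ is conjugate self-dual.
\end{lemma}

\begin{proof}
The Asai transfer $\As\pi$ is an isobaric automorphic representation of
$\GL_4(\A_F)$ \cite{Ramakrishnan,Krishnamurthy}. Its Satake parameters
have modulus one, so its cuspidal constituents are unitary. Hence
$L^S(s,\As\pi)$ has polynomial growth and has no poles off the line
$\Re s=1$. It has no zeros on that line \cite{JS76}. The same is true
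after twisting by the quadratic character $\eta$ of $K/F$, and
\[
 L^S(s,\As\pi)\,L^S(s,\As\pi\otimes\eta)=L^S(s,\pi\times\pi^c).
\]
By \cite{JS81}, the right side has a pole at $1+i\tau$ only if
$\pi^c\otimes|\cdot|_K^{i\tau}\simeq\pi^\vee$, and such a pole is
simple. The archimedean components force $\tau=0$. Finally, the Asai
series of $\pi^\vee$ has the complex conjugate coefficients.
\end{proof}

We put
\[
 A^*(\varphi)=\lim_{s\to0}s^bA(s,\varphi).
\]
By \eqref{eq:asai}, this is a nonzero multiple of
$\prod_{v\in S}A_v(0,W_v)$.

\subsection{Separating the two main terms}

\begin{proposition}\label{prop:vector}
Let $m\geq1$. There is a test vector $\varphi$ with the following
properties, where $t$ ranges over the ideles in
Lemma~\ref{lem:torsion}\textup{(i)}.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $W_\p(a(y))$ is the characteristic function of
$1+\p^m\OO_{K,\p}$.
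\item $A^*(\varphi)\neq0$, and $A^*(\varphi_t)=0$ for $t\neq1$.
\item If $\pi$ is not conjugate self-dual, then
$A^*((\widetilde\varphi)_{t^{-1}})=0$ for every $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
At a finite place, the Kirillov model contains every locally constant
function of compact support. We may therefore define $W_\p$ by (a). At
every other finite $v\in S$, let $W_v(a(y))$ be the characteristic
function of $\OO_{K,v}^\times$. Then $A_v(0,W_v)>0$ at all these
places. If $v\neq\p$ ramifies in $K$ and $t_v$ is a uniformizer, then
$t_vF_v^\times$ contains no unit. So the local factor of
$A^*(\varphi_t)$ at $v$ is zero.

At an archimedean place, choose a $\mathrm U(2)$-finite $W_v$ with
$\int_{\C^\times}W_v(a(y))\,d^\times y\neq0$
\cite[Theorem~6.4]{JL}, and average it over the unit circle. Then
$A_v(0,W_v)$ is a nonzero multiple of this integral. We have now
arranged (a) and (b).

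Suppose that $\pi$ is not conjugate self-dual. There is a place
$v\notin S$ that splits as $w\bar w$ and satisfies
$\pi_{\bar w}\not\simeq\pi_w^\vee$. Otherwise
$L^S(s,\pi\times\pi^c)$ and $L^S(s,\pi\times\pi^\vee)$ would differ
only at inert primes. Both would then have a pole at $s=1$, contrary to
\cite{JS81}.

Let $q=\Nm v$, and let $\alpha_1,\alpha_2$ and $\beta_1,\beta_2$ be the
Satake parameters at $w$ and $\bar w$. For $k\in\Z$, let $W^k$ be the
translate by $a(\varpi_w^k)$ of the normalized spherical function on
$\GL_2(K_v)$. Put $c_k=A_v(0,W^k)$ and
$\tilde c_k=A_v(0,\widetilde{W^k})$, giving $\OO_{F,v}^\times$ volume
one. By the formula for the spherical function and \eqref{eq:tilde}, we
have for $|z|=1$
\begin{align*}
 \sum_kc_kz^k
 &=\prod_{i=1}^2(1-\alpha_izq^{-1/2})^{-1}(1-\beta_iz^{-1}q^{-1/2})^{-1},\\
 \sum_k\tilde c_kz^k
 &=\prod_{i=1}^2(1-\beta_i^{-1}zq^{-1/2})^{-1}
   (1-\alpha_i^{-1}z^{-1}q^{-1/2})^{-1}.
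\end{align*}
The poles outside the unit circle are $q^{1/2}\alpha_i^{-1}$ and
$q^{1/2}\beta_i$, respectively. These multisets differ, so the two
sequences are linearly independent. Hence some finite linear
combination $W_v$ of the $W^k$ satisfies
\[
 A_v(0,W_v)\neq0,\qquad A_v(0,\widetilde{W_v})=0.
\]
It is fixed by $a(\OO_{K,v}^\times)$. We add $v$ to $S$ and use this
$W_v$. Properties (a) and (b) persist, and (c) holds because $t_v=1$.
\end{proof}

\section{Hecke eigenvalues on sparse lattices}\label{sec:lattices}

In this section, implied constants and the letter $C$ may depend on
$K$, $\p$, $\pi$, $S$, $\delta$, and the fixed parameters $\theta$ and
$t$ below.

\subsection{The mean over primes}

\begin{lemma}[cf.\ \cite{EMS}]\label{lem:primes}
For $z\geq3$,
\[
 \sum_{\Nm w\leq z}\frac{(\lambda_w^*)^{3/2}-1}{\Nm w}
 \leq-\frac1{64}\log\log z+O(1).
\]
\end{lemma}

\begin{proof}
For $w$ not above $S$, the number $y_w=|\lambda(w)|^2-1\in[-1,3]$ is
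the Hecke eigenvalue of the adjoint lift $\Pi$ of $\pi$. This is an
isobaric representation of $\GL_3(\A_K)$ \cite{GJ}. By \cite{JS81},
$L^S(s,\Pi)=L^S(s,\pi\times\pi^\vee)/\zeta^S_K(s)$ is finite and
nonzero at $s=1$, while $L^S(s,\Pi\times\Pi^\vee)$ has a pole there.
For any bounded sequence $(a_w)$, one has
\[
 \sum_{\Nm w\leq z}\frac{a_w}{\Nm w}
 =\sum_w\frac{a_w}{\Nm w^{1+1/\log z}}+O(1).
\]
It follows that
\[
 \sum_{\Nm w\leq z}\frac{y_w}{\Nm w}=O(1),
 \qquad
 \sum_{\Nm w\leq z}\frac{y_w^2}{\Nm w}\geq\log\log z-O(1).
\]
On $[-1,3]$, Taylor's formula gives
$(1+y)^{3/4}\leq1+\frac34y-\frac1{64}y^2$. The lemma follows.
\end{proof}

\subsection{The mean over a box}

We need an upper bound of the kind proved by Nair--Tenenbaum \cite{NT},
uniformly as the lattice varies. We give a direct proof. Consider
triples $(M,\beta,\mathfrak b)$ of the following two types:
\begin{enumerate}[label=\textup{(\Roman*)},leftmargin=*]
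\item $M$ is an $\OO_F$-submodule of $\OO_K$ containing $\p^n\OO_K$ for
some $n$, and $\beta=0$, $\mathfrak b=\OO_F$;
\item $M=\OO_F$, $\beta\in\OO_K\setminus\OO_F$, and $\mathfrak b$ is
the prime-to-$\p$ part of $(\Im\beta)\OO_F$.
\end{enumerate}

\begin{proposition}\label{prop:box}
Fix $0<\theta<1$. Let $(M,\beta,\mathfrak b)$ be as above, let $(e_i)$
be a $\Z$-basis of $M$, and let
\[
 \B=\Bigl\{\beta+\sum_ix_ie_i:\ x_i\in\Z,\ |x_i|\leq T_i\Bigr\}.
\]
Suppose that $R\geq3$, that $\|\alpha\|\leq R$ on $\B$, and that
$T_i\geq R^\theta$ for all $i$. Then
\[
 \frac1{\#\B}\sum_{\alpha\in\B}\lambda^*(\alpha)
 \ll\Nm\mathfrak b\,(\log R)^{-1/100}.
\]
\end{proposition}

\begin{proof}
We may assume that $R$ is large. Write $\E$ for the average over $\B$,
and $\E^*$ for the Haar average over $\prod_{v\neq\p}(\beta+M_v)$. Let
$\mathfrak m\subseteq\OO_F$ be an ideal prime to $\p$ with
$\Nm\mathfrak m\leq R^\theta$. A function $\Phi$ of $\alpha$ modulo
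$\mathfrak m\OO_K$ has period $\Nm\mathfrak m$ in each $x_i$. Therefore
\begin{equation}\label{eq:model}
 \E\Phi=\E^*\Phi+O\bigl(\Nm\mathfrak m\,R^{-\theta}\,\E^*|\Phi|\bigr).
\end{equation}
Also $M_v\supseteq\OO_{F,v}$ for $v\neq\p$. Hence every ideal
$\mathfrak d\subseteq\OO_K$ prime to $\p$ satisfies
\begin{equation}\label{eq:density}
 \E^*\mathbf 1_{\mathfrak d\mid\alpha}
 \leq\Nm(\mathfrak d\cap\OO_F)^{-1}.
\end{equation}

\emph{Step 1: a divisor bound.}
Let $1\leq z\leq R$. Call an ideal of $\OO_K$ \emph{admissible} if it
is prime to $\p$ and no prime above a place $v$ with $\Nm v\leq z$
divides it exactly once. For $\alpha\neq0$, let $\mathfrak r_z(\alpha)$
be the admissible divisor of $\alpha$ of largest norm. Put
$\mathfrak r_z(0)=\OO_K$. With $\tau$ the divisor function on ideals,
we claim that
\begin{equation}\label{eq:divisor}
 \E\,\tau(\mathfrak r_z)^4\ll\Bigl(\frac{\log R}{\log2z}\Bigr)^C.
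\end{equation}

We follow Landreau \cite{Landreau}. Since
$\Nm\mathfrak r_z\leq R^{2d}$, only $O(1)$ prime factors of
$\mathfrak r_z$, counted with multiplicity, have norm above
$R^{\theta/8}$. The others can be grouped into $O(1)$ ideals of norm at
most $R^{\theta/4}$. Let $\mathfrak d_0$ be one of these with the most
divisors, and put $\mathfrak d=\gcd(\mathfrak d_0^2,\mathfrak r_z)$.
Then $\mathfrak d$ is an admissible divisor of $\alpha$ with
$\Nm\mathfrak d\leq R^{\theta/2}$. Since $\tau$ is submultiplicative,
$\tau(\mathfrak r_z)^4\ll\tau(\mathfrak d)^C$. Now \eqref{eq:model} and
\eqref{eq:density} give
\[
 \E\,\tau(\mathfrak r_z)^4
 \ll\sum_{\substack{\mathfrak d\text{ admissible}\\ \Nm\mathfrak d\leq R}}
 \frac{\tau(\mathfrak d)^C}{\Nm(\mathfrak d\cap\OO_F)}
 \ll\prod_{\Nm v\leq z}\bigl(1+O(\Nm v^{-2})\bigr)
 \prod_{z<\Nm v\leq R}\bigl(1+O(\Nm v^{-1})\bigr).
\]
The finitely many ramified places only affect the constant. This proves
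\eqref{eq:divisor}.

\emph{Step 2: the small primes.}
Put $J=\lfloor(\log\log R)^2\rfloor$ and $z=R^{\theta/(4J)}$. For
$v\neq\p$ with $\Nm v\leq z$, define $Z_v$ by
\[
 1+Z_v(\alpha)=\prod_{w\mid v,\ \ord_w\alpha=1}(\lambda_w^*)^{3/2},
 \qquad\text{and put}\qquad P=\prod_v(1+Z_v).
\]
The function $Z_v$ is periodic modulo $v^2$. It satisfies $|Z_v|\leq7$
and $\E^*|Z_v|\leq14/\Nm v$.

For a set $\mathcal T$ of these places, write
$Z_{\mathcal T}=\prod_{v\in\mathcal T}Z_v$. Let
$P_J=\sum_{\#\mathcal T\leq J}Z_{\mathcal T}$. If exactly $\nu$ of the
$Z_v(\alpha)$ are nonzero, then
\[
 |P-P_J|\leq8^\nu\mathbf 1_{\nu>J}\leq2^{-J}16^\nu
 \leq2^{-J}\tau(\mathfrak r_1)^4.
\]
So $\E|P-P_J|\ll2^{-J}(\log R)^C$ by \eqref{eq:divisor}.

Each term of $P_J$ is periodic modulo an ideal of norm at most
$z^{2J}=R^{\theta/2}$. The $Z_v$ are independent under $\E^*$, so
\eqref{eq:model} gives the first of the following bounds:
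\begin{align*}
 |\E P_J-\E^*P_J|&\ll R^{-\theta/2}\prod_v(1+\E^*|Z_v|)
 \ll R^{-\theta/2}(\log R)^C,\\
 |\E^*P_J-\E^*P|&\leq2^{-J}\prod_v(1+2\E^*|Z_v|)
 \ll2^{-J}(\log R)^C.
\end{align*}
Consequently,
\[
 \E P\leq\exp\Bigl(\sum_v\E^*Z_v\Bigr)+O\bigl((\log R)^{-1}\bigr).
\]

Let $v\nmid\mathfrak b$ be unramified in $K$. The event
$v\OO_K\mid\alpha$ has probability $\Nm v^{-2}$ in type (I). It is
impossible in type (II), since $\Im\alpha=\Im\beta$. For split $v$ and
$w\mid v$, the event $\ord_w\alpha=1$ has probability
$\Nm v^{-1}-\Nm v^{-2}$ in both types. Whether $v$ is split or inert,
we obtain
\[
 \E^*Z_v=\sum_{w\mid v}\frac{(\lambda_w^*)^{3/2}-1}{\Nm w}+O(\Nm v^{-2}).
\]
The places dividing $\mathfrak b$ change the exponential by a factor at
most $\exp(C\sum_{v\mid\mathfrak b}\Nm v^{-1})\ll\Nm\mathfrak b$. By
Lemma~\ref{lem:primes},
\[
 \E P\ll\Nm\mathfrak b\,(\log z)^{-1/64}.
\]

\emph{Step 3: conclusion.}
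By definition, $\lambda^*\leq P^{2/3}\tau(\mathfrak r_z)$. H\"older's
inequality and the two previous steps give
\[
 \E\lambda^*\leq(\E P)^{2/3}\bigl(\E\,\tau(\mathfrak r_z)^3\bigr)^{1/3}
 \ll\Nm\mathfrak b\,(\log R)^{-1/96}J^C.
\]
This implies the assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lattice}}

We may assume that $n$ is large. Let $\Sigma(R)$ be the sum of
$\lambda^*(\alpha)$ over the $\alpha\in\Lambda_n$ with
$\Im(t\alpha)\neq0$ and $\|\alpha\|\leq R$. It suffices to show that
\begin{equation}\label{eq:dyadic}
 \sum_{R=1,2,4,\dots}R^{-d}\,\Sigma(R)\,V(R/X)\ll(\log X)^{-1/100}.
\end{equation}

\emph{The case $t=1$.}
Here $\Im\alpha$ is a nonzero element of $\p^n$ of size $O(R)$. Every
nonzero element of $\p^n$ has size at least $X$. So $\Sigma(R)=0$
unless $R\gg X$, and $\Im\alpha$ takes $O((R/X)^d)$ values.

For each value, choose one element $\beta$ of the sum attaining it. All
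the others lie in a box of type (II) around $\beta$, with sides
$T_i\asymp R$ in a fixed basis of $\OO_F$. Moreover
$\Nm\mathfrak b\ll(R/X)^d$. Proposition~\ref{prop:box} gives
\[
 \Sigma(R)\ll R^d(R/X)^{2d}(\log X)^{-1/100},
\]
and \eqref{eq:dyadic} follows.

\emph{The case of irrational torsion $t$.}
Write $t^\ell=\kappa f$ with $\ell\geq2$, $\kappa\in\OO_K$ and
$f\in F_\p^\times$. We first prove that
\begin{equation}\label{eq:liouville}
 \|\alpha\|\gg X^{1/\ell}\qquad(0\neq\alpha\in\Lambda_n).
\end{equation}
The element $f\,\Im(\kappa\alpha^\ell)=\Im((t\alpha)^\ell)$ is a
$\p$-adically bounded multiple of $\Im(t\alpha)$. Thus
$\Im(\kappa\alpha^\ell)\in\OO_F$ is divisible by $\p^{n-O(1)}$. If it
is nonzero, then $\|\alpha\|^\ell\gg X$.

If it is zero, then $\zeta=t\alpha/\overline{t\alpha}$ is an $\ell$-th
root of unity in $K_\p$. We have $\zeta\neq1$ because
$t\notin K^\times F_\p^\times$. Since $\zeta\bar\zeta=1$, the element
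$\zeta-1$ is invertible in $K_\p$, even if $\p$ splits. There are
finitely many possible $\zeta$, and
$\Im(t\alpha)=\delta(\zeta-1)\overline{t\alpha}$. Hence
$\alpha\in\p^{n-O(1)}\OO_K$ and $\|\alpha\|\gg X$. This proves
\eqref{eq:liouville}.

Let $\mu_1\leq\dots\leq\mu_{2d}$ be the successive minima of
$\Lambda_n$. This lattice is an $\OO_F$-module, and any $d+1$ vectors
that are independent over $\Q$ span $K$ over $F$. Therefore
$\mu_d\ll\mu_1$ and $\mu_{2d}\ll\mu_{d+1}$. Since
$[\OO_K:\Lambda_n]\asymp X^d$, Minkowski's second theorem and
\eqref{eq:liouville} give
\[
 \mu_1\mu_{2d}\asymp X,\qquad
 \mu_1\gg X^{1/\ell},\qquad \mu_{2d}\ll X^{1-1/\ell}.
\]
Choose a reduced basis $(e_i)$, so that
$\|\sum x_ie_i\|\asymp\max_i|x_i|\mu_i$; see
\cite[Chapter~VIII]{Cassels}. The points of $\Lambda_n$ of size at most
$R$ then lie in a box with sides $T_i=CR/\mu_i$. For $R\geq\mu_1$, this
box has $O((R/\mu_1)^d+(R^2/X)^d)$ points.

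For $R\leq X^{1-1/(2\ell)}$, we use the divisor bound
$\lambda^*(\alpha)\ll_\varepsilon X^\varepsilon$ and obtain
\[
 R^{-d}\,\Sigma(R)\ll_\varepsilon X^{\varepsilon-d/(2\ell)}.
\]
These $R$ contribute a negative power of $X$ to \eqref{eq:dyadic}.

For $R>X^{1-1/(2\ell)}$, we have $\mu_{2d}\ll R^{1-1/(2\ell)}$. So
$T_i\gg R^{1/(2\ell)}$ for all $i$, and the box has $O((R^2/X)^d)$
points, each of size $O(R)$. Proposition~\ref{prop:box} in type (I),
with $\theta=1/(3\ell)$, gives
\[
 R^{-d}\,\Sigma(R)\ll(R/X)^d(\log X)^{-1/100}.
\]
The sum of $(R/X)^dV(R/X)$ over dyadic $R$ is bounded, so
\eqref{eq:dyadic} holds in this case too.\qed

\section{The first moment}\label{sec:moment}

\subsection{Splitting the period}

Let $\varphi$ be a test vector, and let $x\in F_\p^\times$ be large. We
view $x$ as an adele supported at $\p$, and write $|x|$ for its
$\p$-adic absolute value. As in \cite{Venkatesh}, we reach ramified
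twists by translating $\varphi$ by $u(x)$.

For $y\in\A_K^\times$, put $\rho(y)=|y|_K^{1/2}|x|$. For $j\in\{0,1\}$
and $t\in\A_K^\times$, define
\[
 f_{x,j}(t)=\int_{F^\times\backslash\A_F^\times}
 \varphi(a(ty)u(x))\,(\log\rho(ty))^j\,d^\times y.
\]
The integral converges by the rapid decay of cusp forms, and $f_{x,j}$
descends to a locally constant function on $\G$. Fourier inversion
gives, for each character $\chi_0$ of $\Delta$,
\begin{equation}\label{eq:inversion}
 \sum_{\sigma\in\Delta}\chi_0(\sigma)f_{x,j}(\sigma)
 =\#\Delta\sum_{\chi'|_\Delta=\chi_0}\widehat f_{x,j}(\chi'),
 \qquad
 \widehat f_{x,j}(\chi')=\int_\G f_{x,j}\,\chi'.
\end{equation}
We shall see that the right side is a weighted sum of central values or
derivatives. We evaluate the left side.

Let $\iota_x\in\A_F^\times$ have component $-x^{-2}$ at $\p$ and $1$
elsewhere. In $\GL_2(F_\p)$,
\[
 \wl\,u(x)=x\cdot a(-x^{-2})\,u(-x)
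 \begin{pmatrix}1&0\\x^{-1}&1\end{pmatrix}.
\]
The last matrix fixes $\varphi$ when $|x|$ is large. Left invariance of
$\varphi$ under $\wl\in\GL_2(K)$ therefore gives
\begin{equation}\label{eq:functional}
 \varphi(a(y)u(x))
 =\varepsilon_x\,\widetilde\varphi\bigl(a(y^{-1}\iota_x)u(-x)\bigr),
 \qquad \varepsilon_x=\omega_\p(-x^{-1}).
\end{equation}
Note that $\rho(y^{-1}\iota_x)=\rho(y)^{-1}$.

Choose a smooth function $h$ on $(0,\infty)$ with $h(r)+h(1/r)=1$ and
$h(r)=0$ for $r\leq\frac12$. Put $h_j(r)=h(r)(\log r)^j$ and
\[
 I_j(\varphi,t,x)=\int_{F^\times\backslash\A_F^\times}
 \varphi(a(ty)u(x))\,h_j(\rho(ty))\,d^\times y.
\]
Since $(\log r)^j=h_j(r)+(-1)^jh_j(1/r)$, equation
\eqref{eq:functional} yields
\begin{equation}\label{eq:split}
 f_{x,j}(t)=I_j(\varphi,t,x)
 +(-1)^j\varepsilon_x\,I_j(\widetilde\varphi,t^{-1},-x).
\end{equation}

\subsection{Asymptotics}

\begin{proposition}\label{prop:half}
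Fix a test vector $\varphi$ and a finite idele $t$, and let
$|x|\to\infty$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $t_\p=1$, then
\[
 I_j(\varphi,t,x)=\bigl(A^*(\varphi_t)+o(1)\bigr)
 \frac{(\log|x|)^{j+b}}{(j+b)!}.
\]
\item If $t_\p$ is irrational torsion, then $I_j(\varphi,t,x)=o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:fourier}, for $y\in\A_F^\times$ we have
\[
 \varphi(a(ty)u(x))=\sum_{\alpha\in K^\times}
 W(a(\alpha ty))\,\psi_F\bigl(y_\p x\,\Im(t_\p\alpha)\bigr).
\]
Write $I_j=I'+I''$, where $I'$ collects the terms with
$\Im(t_\p\alpha)=0$. Both partial sums are invariant under $F^\times$.

In case (ii) we have $I'=0$. In case (i) these terms are indexed by
$F^\times$, and unfolding gives
\[
 I'=\int_{\A_F^\times}W(a(ty))\,h_j(\rho(t)|y|)\,d^\times y
 =\frac1{2\pi i}\int_{\Re s=1}H_j(s)\,\rho(t)^sA(s,\varphi_t)\,ds.
\]
Here $H_0(s)=s^{-1}\int_0^\infty h'(r)r^{-s}\,dr$ and $H_1=-H_0'$. Thus
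$H_j(s)-s^{-1-j}$ is entire, and $H_j$ decays rapidly in vertical
strips. By \eqref{eq:asai} and Lemma~\ref{lem:asai}, we may move the
contour to $\Re s=-\frac14$, crossing a pole only at $s=0$. The new
integral is $O(|x|^{-1/4})$. The residue is a polynomial in
$\log\rho(t)=\log|x|+O(1)$ of degree at most $j+b$, and its coefficient
in that degree is $A^*(\varphi_t)/(j+b)!$.

It remains to prove that $I''=o(1)$. Fix $e_0\geq1$ such that
$a(1+\p^{e_0}\OO_{F,\p})$ fixes $W$, and average the integrand over
$y\mapsto yu$ with $u\in1+\p^{e_0}\OO_{F,\p}$. This removes the term
indexed by $\alpha$ unless
\begin{equation}\label{eq:survive}
 |y_\p x\,\Im(t_\p\alpha)|\leq C.
\end{equation}

There is a compact set $\Omega$ of ideles of $F$ of norm one such that
every idele class has a representative $y=r^{-1}y_0$. Here
$y_0\in\Omega$, and $r>0$ is embedded diagonally at infinity. After
multiplying $\Omega$ by a rational number, we may assume that
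$W(a(\alpha ty))=0$ unless $\alpha\in\OO_K$. Then \eqref{eq:survive}
places $\alpha$ in the lattice $\Lambda_n$ attached to $t_\p$, for an
integer $n$ with $X^d=\Nm\p^n\asymp|x|$.

Enlarge $S$ so that $t$ and the elements of $\Omega$ are units outside
$S$. We have $|\alpha ty|_K^{1/2}\asymp r^{-d}$, so the local bounds of
Section~\ref{sec:prelim} give
\[
 W(a(\alpha ty))\ll r^{-d}\,\lambda^*(\alpha)\,(1+\|\alpha\|/r)^{-6d}.
\]
Also $\rho(ty)\asymp(X/r)^d$. Hence $h_j(\rho(ty))$ vanishes unless
$r\leq CX$, and it is $O(1+|\log(X/r)|)$. Finally,
\[
 \int_0^{CX}\frac{1+|\log(X/r)|}{r^d\,(1+\|\alpha\|/r)^{6d}}\,\frac{dr}r
 \ll\|\alpha\|^{-d}\,V(\|\alpha\|/X).
\]
Theorem~\ref{thm:lattice} now shows that $I''\ll(\log X)^{-1/100}$.
\end{proof}

\begin{corollary}\label{cor:moment}
Let $\varphi$ be as in Proposition~\ref{prop:vector}, and let $\chi_0$
be a character of $\Delta$. For every sufficiently large
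$x\in F_\p^\times$, there are $j\in\{0,1\}$ and a character $\chi'$ of
$\G$ extending $\chi_0$ such that $\widehat f_{x,j}(\chi')\neq0$. If
$\pi$ is not conjugate self-dual, one may take $j=0$.
\end{corollary}

\begin{proof}
Put $B=\sum_t\chi_0(t)A^*((\widetilde\varphi)_{t^{-1}})$, the sum being
over the chosen representatives of kind (i). Apply
Proposition~\ref{prop:half} to both terms of \eqref{eq:split}. By
Lemma~\ref{lem:torsion} and Proposition~\ref{prop:vector}(b),
\[
 \sum_{\sigma\in\Delta}\chi_0(\sigma)f_{x,j}(\sigma)
 =\bigl(A^*(\varphi)+(-1)^j\varepsilon_xB+o(1)\bigr)
 \frac{(\log|x|)^{j+b}}{(j+b)!}.
\]
For at least one $j$, the number $A^*(\varphi)+(-1)^j\varepsilon_xB$
has modulus at least $|A^*(\varphi)|>0$. If $\pi$ is not conjugate
self-dual, then $B=0$ by Proposition~\ref{prop:vector}(c), and $j=0$
works. We conclude by \eqref{eq:inversion}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

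Choose $\varphi$ by Proposition~\ref{prop:vector}, and put
$U_m=1+\p^m\OO_{K,\p}$. Only finitely many characters of $\G$ have a
given conductor. So let $\chi$ be a character with $n=n(\chi)\geq2m$
large.

The map $z\mapsto\chi_\p(1+z)$ is an additive character of
$\p^{n-m}\OO_{K,\p}$ which is trivial on the elements of $F_\p$. It
therefore factors through $\Im$. Hence there is $x\in F_\p$ such that
\begin{equation}\label{eq:derivative}
 \chi_\p(1+z)=\psi_\p(-xz)\qquad(z\in\p^{n-m}\OO_{K,\p}).
\end{equation}
Let $e_1$ be the least integer such that $\psi_\p$ is trivial on
$\p^{e_1}\OO_{K,\p}$. Then $\ord_\p x=e_1-n$, so $x$ is large. Since
$\Delta$ has finitely many characters, Corollary~\ref{cor:moment}
applies with $\chi_0=\chi|_\Delta$ for all large $n$. Let $j$ and
$\chi'$ be as in that corollary.

By the theory of the Hecke integral \cite[Section~11]{JL},
\begin{align*}
 Z(s)&:=\int_{K^\times\backslash\A_K^\times}
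 \varphi(a(y)u(x))\,\chi'(y)\,|y|_K^{s-1/2}\,d^\times y\\
 &\phantom{:}=L(s,\pi\otimes\chi')\,Q(s)
 \int_{U_m}\psi_\p(xy)\chi'_\p(y)\,d^\times y,
\end{align*}
where $Q$ is holomorphic near $s=\frac12$. Up to a positive constant,
$\widehat f_{x,j}(\chi')$ is the $j$-th derivative of
$|x|^sZ(\frac{1+s}2)$ at $s=0$. As it is nonzero, we obtain
\begin{equation}\label{eq:two-facts}
 \ord_{s=1/2}L(s,\pi\otimes\chi')\leq j,
 \qquad
 \int_{U_m}\psi_\p(xy)\chi'_\p(y)\,d^\times y\neq0.
\end{equation}

Let $z\in\p^{n-m}\OO_{K,\p}$. For $y\in U_m$ we have
$xz(y-1)\in\p^{e_1}\OO_{K,\p}$. The substitution $y\mapsto y(1+z)$
therefore multiplies the last integral by
$\psi_\p(xz)\chi'_\p(1+z)$, and this factor must be $1$. Comparing with
\eqref{eq:derivative}, we see that $\xi=\chi'/\chi$ is trivial on
$\G_{n-m}$. It is trivial on $\Delta$ by construction.

If $\pi$ is not conjugate self-dual, then $j=0$, and
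\eqref{eq:two-facts} gives the assertion. Otherwise
$(\pi\otimes\chi')^c\simeq(\pi\otimes\chi')^\vee$, so the functional
equation shows that the order of vanishing is congruent to
$e(\pi,\chi')$ modulo $2$. It is at most one, and hence equals
$e(\pi,\chi')$.\qed

\subsection{Proof of Theorem~\ref{thm:almost-all}}

We use two known results on Galois conjugation. There is a number field
$L$, depending only on $\pi$, such that the following hold for every
character $\chi$ of $\G$ and every $\gamma\in\Aut(\C/L)$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $L(\frac12,\pi\otimes\chi)\neq0$ if and only if
$L(\frac12,\pi\otimes\chi^\gamma)\neq0$. This follows from the
algebraicity and Galois equivariance of critical values for $\GL_2$
over a number field \cite{Hida}.
\item If $\pi$ is conjugate self-dual, then $L(s,\pi\otimes\chi)$ has a
simple zero at $\frac12$ if and only if $L(s,\pi\otimes\chi^\gamma)$
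does.
\end{enumerate}
To explain (b), note that $\pi^c\simeq\pi$, so $\pi$ is the base change
of a cuspidal representation $\pi_0$ of $\GL_2(\A_F)$
\cite{Langlands}. The archimedean components of $\pi_0$ are the
discrete series of weight two. Its central character is totally even
and equals $1$ or $\eta$, so it is trivial. The Gross--Zagier formula
of \cite[Theorem~1.2]{YZZ} then says that a simple zero is equivalent
to the nonvanishing of the $\chi$-component of a Heegner point on the
abelian variety attached to $\pi_0$. This condition is preserved by
$\gamma$.

Choose a multiple $D$ of $p\cdot\#\Delta$ such that
$L\cap\Q^{\mathrm{ab}}\subseteq\Q(\mu_D)$, and put $m=\ord_pD$. Since
$F_\p=\Q_p$, we have $\G_n\simeq\Z_p$ and $\G_{n+1}=\G_n^p$ for large
$n$. If $n(\chi)$ is large, it follows that $\chi^D$ is a character of
$\G/\Delta\simeq\Z_p$ with $n(\chi^D)=n(\chi)-m$. It also follows that
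every character $\xi$ of $\G/\Delta$ with $n(\xi)\leq n(\chi)-m$ is a
power of $\chi^D$.

The character given by Theorem~\ref{thm:main} thus has the form
$\chi\xi=\chi^{1+Dk}$. Every prime dividing the order of $\chi$ divides
$D$. By the choice of $D$, we get $\chi\xi=\chi^\gamma$ for some
$\gamma\in\Aut(\C/L)$. By (a) and (b), the twists by $\chi$ and
$\chi\xi$ have the same order of vanishing. This order is zero if $\pi$
is not conjugate self-dual. Otherwise it is at most one, and equals
$e(\pi,\chi)$ by parity.

Finally, let $F=\Q$ and let $\pi$ correspond to a modular elliptic
curve $E/K$. Then $\pi$ has trivial central character, so
$\pi^\vee\simeq\pi$. By strong multiplicity one and the isogeny theorem
\cite{Faltings}, $\pi^c\simeq\pi$ if and only if $E^c$ is $K$-isogenous
to $E$. Hence $e(\pi,\chi)=e(E,\chi)$, and
Conjecture~\ref{conj:mazur} follows.\qed

\subsection{Proof of Corollary~\ref{cor:padic}}

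Let $\nu$ be a character of large finite order of the cyclotomic
$\Z_p$-extension of $K$. Then $\mu\nu$ is ramified at every prime above
$p$. If $\pi\otimes\mu\nu$ is conjugate self-dual, its central
character gives $\omega\omega^c(\mu\mu^c)^2\nu^4=1$. This holds for
only finitely many $\nu$, and we choose $\nu$ outside that set.

Apply Theorem~\ref{thm:main} to $\pi\otimes\mu\nu$, with any $\p\mid p$,
with $m=1$, and with characters trivial on $\Delta$. We obtain
characters $\chi'$ of $\G/\Delta$ of arbitrarily large conductor such
that $L(\frac12,\pi\otimes\mu\nu\chi')\neq0$. Each $\chi=\nu\chi'$
factors through $\Gal(\widetilde K/K)$. The character $\chi'$ is
unramified outside $\p$ and has large conductor at every prime above
$\p$. So $\mu\chi$ is ramified at all primes above $p$.\qed

\begin{thebibliography}{99}

\bibitem{AN}
E.~Aflalo and J.~Nekov\'a\v r, \emph{Non-triviality of CM points in
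ring class field towers}, Israel J. Math. \textbf{175} (2010).

\bibitem{ACC}
P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le~Hung,
J.~Newton, P.~Scholze, R.~Taylor and J.~Thorne, \emph{Potential
automorphy over CM fields}, Ann. of Math. \textbf{197} (2023).

\bibitem{BW}
D.~Barrera Salazar and C.~Williams, \emph{$P$-adic $L$-functions for
$\GL_2$}, Canad. J. Math. \textbf{71} (2019).

\bibitem{BCGNT}
G.~Boxer, F.~Calegari, T.~Gee, J.~Newton and J.~Thorne, \emph{The
Ramanujan and Sato--Tate conjectures for Bianchi modular forms}, Forum
Math. Pi \textbf{13} (2025).

\bibitem{CN}
A.~Caraiani and J.~Newton, \emph{On the modularity of elliptic curves
over imaginary quadratic fields}, arXiv:2301.10509.

\bibitem{Cassels}
J.~W.~S. Cassels, \emph{An introduction to the geometry of numbers},
Springer, 1959.

\bibitem{Cornut}
C.~Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent.
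Math. \textbf{148} (2002).

\bibitem{CV}
C.~Cornut and V.~Vatsal, \emph{Nontriviality of Rankin--Selberg
$L$-functions and CM points}, in $L$-functions and Galois
representations, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem{EMS}
P.~D.~T.~A. Elliott, C.~J. Moreno and F.~Shahidi, \emph{On the absolute
value of Ramanujan's $\tau$-function}, Math. Ann. \textbf{266} (1984).

\bibitem{Faltings}
G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten
\"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).

\bibitem{Flicker}
Y.~Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math.
France \textbf{116} (1988).

\bibitem{GJ}
S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic
representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup.
\textbf{11} (1978).

\bibitem{Greenberg}
R.~Greenberg, \emph{Elliptic curves and $p$-adic deformations}, in
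Elliptic curves and related topics, CRM Proc. Lecture Notes 4, 1994.

\bibitem{Hida}
H.~Hida, \emph{On the critical values of $L$-functions of $\GL(2)$ and
$\GL(2)\times\GL(2)$}, Duke Math. J. \textbf{74} (1994).

\bibitem{Holowinsky}
R.~Holowinsky, \emph{Sieving for mass equidistribution}, Ann. of Math.
\textbf{172} (2010).

\bibitem{JL}
H.~Jacquet and R.~P. Langlands, \emph{Automorphic forms on $\GL(2)$},
Lecture Notes in Math. 114, Springer, 1970.

\bibitem{JS76}
H.~Jacquet and J.~Shalika, \emph{A non-vanishing theorem for zeta
functions of $\GL_n$}, Invent. Math. \textbf{38} (1976).

\bibitem{JS81}
H.~Jacquet and J.~Shalika, \emph{On Euler products and the
classification of automorphic representations I, II}, Amer. J. Math.
\textbf{103} (1981).

\bibitem{Krishnamurthy}
M.~Krishnamurthy, \emph{The Asai transfer to $\GL_4$ via the
Langlands--Shahidi method}, Int. Math. Res. Not. (2003).

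\bibitem{Landreau}
B.~Landreau, \emph{A new proof of a theorem of van der Corput}, Bull.
London Math. Soc. \textbf{21} (1989).

\bibitem{Langlands}
R.~P. Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Stud.
96, Princeton, 1980.

\bibitem{Mazur}
B.~Mazur, \emph{Modular curves and arithmetic}, Proceedings of the
International Congress of Mathematicians (Warsaw, 1983).

\bibitem{NT}
M.~Nair and G.~Tenenbaum, \emph{Short sums of certain arithmetic
functions}, Acta Math. \textbf{180} (1998).

\bibitem{Ramakrishnan}
D.~Ramakrishnan, \emph{Modularity of solvable Artin representations of
$\mathrm{GO}(4)$-type}, Int. Math. Res. Not. (2002).

\bibitem{Rohrlich84}
D.~Rohrlich, \emph{On $L$-functions of elliptic curves and
anticyclotomic towers}, Invent. Math. \textbf{75} (1984).

\bibitem{Rohrlich89}
D.~Rohrlich, \emph{Nonvanishing of $L$-functions for $\GL(2)$}, Invent.
Math. \textbf{97} (1989).

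\bibitem{Templier}
N.~Templier, \emph{A nonsplit sum of coefficients of modular forms},
Duke Math. J. \textbf{157} (2011).

\bibitem{VanOrder}
J.~Van Order, \emph{Rankin--Selberg $L$-functions in cyclotomic towers,
I}, preprint.

\bibitem{Vatsal02}
V.~Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math.
\textbf{148} (2002).

\bibitem{Vatsal03}
V.~Vatsal, \emph{Special values of anticyclotomic $L$-functions}, Duke
Math. J. \textbf{116} (2003).

\bibitem{Venkatesh}
A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and
subconvexity}, Ann. of Math. \textbf{172} (2010).

\bibitem{YZZ}
X.~Yuan, S.-W. Zhang and W.~Zhang, \emph{The Gross--Zagier formula on
Shimura curves}, Ann. of Math. Stud. 184, Princeton, 2013.

\end{thebibliography}
\end{document}
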